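# Seiberg–Witten Invariants From Tensor Diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuperberg's 3-manifold invariant and the trisection invariant of Chaidez, Cotler and Cui are contractions of tensor diagrams of polynomial size. We prove that the Seiberg–Witten invariants of closed 4-manifolds are given by such contractions as well. From a triangulation of bounded valence and a Spin$^c$ structure, we construct in polynomial time a diagram in seven fixed tensors whose value, rescaled and rounded, is the Seiberg–Witten invariant up to sign. The invariant can therefore be computed with one #P query, and in polynomial space. We also prove that computing it is #P-hard, even for the spin structure on a homotopy K3 surface. Together these results determine its computational complexity.

## 1. Introduction

Quantum field theory has given low-dimensional topology two kinds of invariants. Those of the first kind, such as the Jones polynomial and the Kuperberg invariant [Ku], are finite contractions of tensors. Their complexity is well understood: typical examples are #P-hard and can be evaluated with a #P oracle [JVW, KS]. Those of the second kind, such as the Seiberg–Witten invariants, count solutions of partial differential equations. Most of what is known about exotic closed 4-manifolds comes from the second kind.

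Chaidez, Cotler and Cui [CCC1] began a search for tensor contractions that detect smooth structures. Their invariant is built from a Hopf triplet and a trisection diagram. Reutter then showed that semisimple oriented field theories cannot separate homeomorphic closed oriented 4-manifolds [Re]. A non-semisimple version of the trisection invariant was defined in [CCC2], but no suitable non-semisimple triplet was found there. Combinatorial invariants have since detected exotic manifolds with boundary [RW], and a state sum has detected a closed non-orientable exotic pair [Hö].

One can also start from gauge theory and try to make it finite. Lipshitz, Manolescu and Wang [LMW] did this for certain Heegaard Floer cobordism maps. Manolescu, Ozsváth and Thurston [MOT] gave an algorithm for the mod 2 Ozsváth–Szabó invariants of closed 4-manifolds. Furuta [Fu] and Bauer–Furuta [BF] approximated the Seiberg–Witten equations by maps between finite-dimensional spaces, whose dimension is supplied by a compactness argument. To our knowledge, none of this work bounds the cost of the closed invariants by that of a polynomial-size tensor contraction, or by polynomial space.

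### 1.1 Main Results

A triangulation has *valence at most $\nu$* if each vertex lies on at most $\nu$ edges. Such triangulations are the combinatorial counterpart of metrics of bounded geometry. Whitney's triangulation procedure [Wh] gives one value of $\nu$ that works for all closed smooth 4-manifolds.

The first main result expresses the Seiberg–Witten invariant as a tensor contraction.

**Theorem 1.1** (see §4). *Fix $\nu$. There is a polynomial-time algorithm whose input is a triangulation of valence at most $\nu$ of a closed, connected, oriented 4-manifold $X$ with $b^+\ge2$, together with a Spin$^c$ structure $\mathfrak s$. Its output is a closed tensor diagram $\mathcal N$ and an integer $m$ such that*
$$\Big|\,2^{-m}|\langle\mathcal N\rangle|-|SW(X,\mathfrak s)|\,\Big|\le\tfrac14 .$$
*Each node of $\mathcal N$ is one of seven fixed tensors on the Hopf algebra $\mathbb Q[\mathbb Z/2]$. In particular, $|SW(X,\mathfrak s)|$ can be computed in polynomial time with one #P query, and hence in polynomial space.*

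We take absolute values to avoid choosing a homology orientation. The second main result is the matching lower bound.

**Theorem 1.2** (see §5). *For all sufficiently large $\nu$, computing $|SW(X,\mathfrak s)|$ from a triangulation of valence at most $\nu$ is #P-hard. This remains true when $X$ is homeomorphic to the K3 surface and $\mathfrak s$ is its spin structure.*

**Corollary 1.3** (see §6). *For such $\nu$, the Seiberg–Witten invariant and the trisection invariant of the Hopf triplet of $\mathbb C[A_5]$ are polynomial-time Turing reducible to each other.*

The main difficulty in Theorem 1.1 is to find a finite-dimensional approximation of polynomial dimension. At bounded geometry, the Laplacian on coexact 1-forms can have eigenvalues that are exponentially small in the volume [Ru]. A connection with small curvature can then be exponentially large in Coulomb gauge, so its harmonic spinors oscillate exponentially fast. This defeats the usual spectral truncation.

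We handle the large part of the connection by exact simplicial linear algebra and absorb it into the transition functions of the spinor bundle. We truncate only the curvature equation, and prove an a priori estimate that uses no spectral gap. The Dirac equation then reduces exactly to a vector bundle of polynomial rank.

**Remark 1.4 (Scope).** The diagram $\mathcal N$ is assembled by a global algorithm. It is neither a local state sum on the triangulation nor the bracket of a Hopf triplet. The valence bound is used in Lemma 2.3, and we claim no polynomial bound for arbitrary triangulations or trisection diagrams.

**Organization.**

- In **§2**, we set up tensor diagrams, smooth models of triangulations, and the Seiberg–Witten equations.
- In **§3**, we reduce the equations to a computable model of polynomial dimension.
- In **§4**, we turn this model into a tensor diagram.
- In **§5**, we calculate examples and prove the hardness theorem.
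- In **§6**, we compare with the trisection invariant.

## 2. Preliminaries

This section covers tensor diagrams (§2.1), the geometry of a triangulation (§2.2), and the Seiberg–Witten equations (§2.3).

### 2.1 Tensor Diagrams

A closed tensor diagram $\mathcal N$ is a directed graph with a tensor at each node, and $\langle\mathcal N\rangle$ is its contraction. Let $e_0,e_1$ be the group basis of $\mathbb Q[\mathbb Z/2]$. Our seven tensors are:

- the product, coproduct and counit;
- the cointegral $e_0+e_1$ and the element $e_1$;
- the character $e_x\mapsto(-1)^x$;
- the map $e_x\otimes e_y\mapsto e_{xy}$, where $xy$ is the product of bits.

**Lemma 2.1 (Sums as Diagrams).** *Given a Boolean circuit computing $G:\{0,1\}^L\to\mathbb Z$, one can construct in polynomial time a diagram with value $2\sum_xG(x)$. This value is determined by one #P query.*

*Proof.* Write $G(x)=(-1)^{\sigma(x)}|G(x)|$. Let $y$ range over nonnegative integers with as many bits as the output of $G$, and let $t$ be a bit. Then
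$$2\sum_xG(x)=\sum_{x,y,t}(-1)^{\sigma(x)+t\,[\,y\ge|G(x)|\,]}.$$
The exponent is computed mod 2 by a circuit of XOR gates, AND gates, copies, discards and the constant 1. Each of these is one of our tensors. Attach a cointegral to each input and the character to the output. The value is determined by the number of inputs on which this circuit returns 1. ∎

### 2.2 Smooth Models

Fix $\nu$. Let $T$ be a combinatorial triangulation of $X$ with $n$ ordered vertices and valence at most $\nu$.

**Convention 2.2.** The letter $C$ denotes constants depending only on $\nu$. A *polynomial* quantity is one bounded by a polynomial in $n$ and in any accuracy parameter under discussion. Running times and bit lengths may also depend polynomially on the input length. A quantity is *approximable* if it can be computed within $1/p$ in time polynomial in $p$ and the input length. Unmarked norms are $L^2$ or $\ell^2$ norms, and $L^2_k$ denotes a Sobolev space.

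Let $U_v$ be the set where the barycentric coordinate of the vertex $v$ exceeds $1/100$. These sets form a good cover with nerve $T$.

**Lemma 2.3 (Smooth Models).** *In polynomial time one can equip $X$ with the following data.*

*(a) An atlas of $O(n)$ cubes $Q_i\cong(0,1)^4$ with bounded overlap, each contained in some $U_{v(i)}$.*

*(b) A metric, and functions $\chi_i$ compactly supported in $Q_i$ with $\sum\chi_i^2=1$.*

*(c) An oriented orthonormal frame over each $U_v$, and lifts to $\mathrm{Spin}(4)$ of the transition functions.*

*Only finitely many local configurations of these data occur as $T$ varies. The coordinate changes, and all the data read in coordinates, are semialgebraic $C^{20}$ functions with algebraic coefficients.*

*Proof.* In dimension four, a compatible smoothing of a PL manifold near a closed subset extends over the manifold, and the resulting diffeomorphism type is unique. This follows from smoothing theory and the 6-connectedness of $PL/O$ [HM].

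Choose smoothings near the vertices, extend them near the edges, and continue up the skeleta. Extensions over distinct simplices of one dimension can be made in disjoint sets. Each choice depends only on the ordered combinatorial type of a bounded neighborhood. There are finitely many types, so we make one choice per type. In the same way, choose finitely many charts covering each 4-simplex.

Color the charts greedily, with boundedly many colors, so that charts of one color are disjoint. Treat the colors in turn, shrinking the charts slightly at each stage. Suppose the charts already treated have semialgebraic coordinate changes of class $C^{25}$. On a compact part of its overlap with them, approximate the next coordinate map by a semialgebraic one, using polynomial approximation and a semialgebraic partition of unity. Splice the approximation in with a cutoff. A sufficiently close approximation is still a chart. There are boundedly many stages, so again only finitely many local choices are made.

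Patch the Euclidean metrics with a semialgebraic partition of unity. Obtain the frames by approximation and Gram–Schmidt. The lifts exist because overlaps of the $U_v$ are contractible. The algorithm stores the finite list of choices. ∎

A fixed semialgebraic function can be evaluated in polynomial time. Hence integrals of explicit expressions in these data with polynomial $C^1$ norm are approximable by Riemann sums. The volume, $|\chi(X)|$ and $|\sigma(X)|$ are at most $Cn$. Sobolev inequalities and local elliptic estimates hold with constant $C$. In particular, a harmonic form $h$ satisfies $\|h\|_{L^2_1}+\|h\|_{L^\infty}\le C\|h\|$.

**Notation 2.4 (Whitney Forms).** Put $\rho_v=\sum_{v(i)=v}\chi_i^2$. For an alternating real 1-cochain $\theta$ and 2-cochain $f$, set
$$\mathrm{Wh}(\theta)=\sum\theta_{uv}\,\rho_u\,d\rho_v,\qquad \mathrm{Wh}(f)=\sum f_{uvw}\,\rho_u\,d\rho_v\wedge d\rho_w .$$
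Then $d\,\mathrm{Wh}=\mathrm{Wh}\,\delta$, and integration over simplices is a left inverse of $\mathrm{Wh}$ [Wh]. Since there are finitely many local types, $C^{-1}\|f\|\le\|\mathrm{Wh}(f)\|\le C\|f\|$.

For a cocycle $f$, define on $U_v$ and $U_v\cap U_t$ respectively
$$\kappa_v(f)=\sum_{u,w}f_{vuw}\,\rho_u\,d\rho_w,\qquad g_{vt}(f)=\sum_wf_{vtw}\,\rho_w .$$
The cocycle identity gives
$$d\kappa_v(f)=\mathrm{Wh}(f),\qquad \kappa_v(f)-\kappa_t(f)=dg_{vt}(f),\qquad \delta g(f)=f. \tag{2.1}$$

**Lemma 2.5 (Closed Forms).** *Every closed 2-form $F\in L^2_1$ can be written as $F=\mathrm{Wh}(f)+db$, where $f$ is a cocycle and $\|f\|+\|b\|_{L^2_2}\le C\|F\|_{L^2_1}$.*

*Proof.* Apply the Poincaré lemma, with interior elliptic estimates, on the open stars and their intersections. This gives $F=da_v$ near $\overline U_v$, and $a_v-a_t=dg_{vt}$ on $U_v\cap U_t$. The $L^2_2$ norm of $a_v$ and the $L^2_3$ norm of $g_{vt}$ are controlled by the nearby $L^2_1$ norm of $F$.

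Then $f=\delta g$ is a cocycle of constants. Put $\sigma_v=\sum_t\rho_t\,(g_{vt}-g_{vt}(f))$. By (2.1), the forms $a_v-\kappa_v(f)-d\sigma_v$ agree on overlaps. They define $b$. Summing the squares of the local estimates gives the bound. ∎

**Notation 2.6 (Fourier Frames).** Consider a Hermitian bundle with a unitary trivialization over each $U_v$. Let $J_\lambda$ be the linear map that sends the standard basis of a coordinate space to the sections
$$\chi_i\,\mu_i^{-1/2}e^{2\pi\sqrt{-1}\,k\cdot x}\,e,\qquad k\in\mathbb Z^4,\ |k|\le\lambda .$$
Here $\mu_i$ is the volume density on $Q_i$, and $e$ runs over the basis sections on $U_{v(i)}$. For real bundles we use sines and cosines. Parseval's identity gives $\|J_\lambda\|\le1$ and
$$\|u-J_\lambda J_\lambda^*u\|_{L^2_j}\le C\lambda^{-1}\|u\|_{L^2_{j+1}},\qquad j=0,1. \tag{2.2}$$
If the transition functions have only polynomially bounded derivatives, then (2.2) holds with a polynomial in place of $C$.

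### 2.3 The Seiberg–Witten Equations

The lifts in Lemma 2.3(c) determine a mod 2 cocycle $w_2$. We encode a Spin$^c$ structure by an integer 2-cocycle $c$ with $c\equiv w_2 \pmod 2$, as follows.

**Definition 2.7 (Spinor Bundles).** Let $\theta$ be a real 1-cochain, and put $f=c+2\delta\theta$. Multiply the lifted transition functions by
$$\exp\big(\pi i\,(g_{vt}(f)-2\theta_{vt})\big).$$
By (2.1), the result is a $\mathrm{Spin}^c(4)$ cocycle. Give its spinor bundles $S^\pm$ the connection that equals the Levi-Civita connection minus $\pi i\,\kappa_v(f)$ over $U_v$.

Taking $\theta=0$ defines $\mathfrak s$, with $c_1(\mathfrak s)=[c]$. Replacing $c$ by $c+2c'$ twists $\mathfrak s$ by $[c']$, so every Spin$^c$ structure arises in this way. We use three properties of the construction.

(a) The local gauge changes $\exp(2\pi i\sum_w\theta_{vw}\rho_w)$ identify the bundles for $\theta$ with those for $0$. Under this identification the connections differ by $-2\pi i\,\mathrm{Wh}(\theta)$.

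(b) Adding an integer cocycle to $\theta$ changes neither the transition functions nor the connection forms.

(c) The connection forms, and the derivatives of the transition functions, are polynomially bounded in terms of $f$, however large $\theta$ is.

By rational linear algebra, choose $\theta_0$ so that $f_0=c+2\delta\theta_0$ has least norm. Use the associated connection as a base point. For a real 1-form $a$, let $\nabla_a$ be this connection minus $2\pi i\,a$, and let $D_a$ be its Dirac operator on $S^+$. The Weitzenböck formula reads
$$\|D_a\phi\|^2=\|\nabla_a\phi\|^2+\langle d^+a,q(\phi)\rangle+\langle\mathcal R\phi,\phi\rangle . \tag{2.3}$$
This fixes the normalization of the quadratic map $q:S^+\to\Lambda^+$, and $|q(\phi)|$ is a fixed positive multiple of $|\phi|^2$. The endomorphism $\mathcal R$ satisfies $|\mathcal R|\le C(1+\|f_0\|)$.

Let $\mathcal H^+$ be the space of harmonic self-dual forms, and let $h\in\mathcal H^+$ have norm 1. The equations
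$$D_a\phi=0,\qquad d^+a=q(\phi)+h \tag{2.4}$$
are perturbed Seiberg–Witten equations with no reducible solutions. Their moduli space is compact, with expected dimension $\frac14(c_1^2-2\chi-3\sigma)$.

If this dimension is negative or odd, then $SW(X,\mathfrak s)=0$. Otherwise write it as $2k$. Then $SW(X,\mathfrak s)$ is obtained by evaluating $c_1(\mathcal L)^k$ on a generic perturbation of the moduli space, where $\mathcal L$ is the base point line bundle [Mo]. This number is unchanged by a homotopy through gauge-invariant Fredholm equations whose total solution set is compact and free of reducibles.

**Lemma 2.8.** *If $SW(X,\mathfrak s)\ne0$, then $\|f_0\|\le C\sqrt n$.*

*Proof.* Since $b^+\ge2$, the unperturbed equations have a solution. Let $F$ be the real curvature form of its determinant connection. The standard pointwise estimate [Mo] gives $|F^+|\le C$. Also $c_1^2\ge2\chi+3\sigma\ge-Cn$, so
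$$\|F^-\|^2=\|F^+\|^2-4\pi^2c_1^2\le Cn .$$
Thus the harmonic representative of $c_1$ has norm at most $C\sqrt n$. Apply Lemma 2.5 to it. ∎

The algorithm first checks the dimension and this bound, and outputs a diagram of value zero if either test fails. From now on, then, $k\le Cn$ and $|\mathcal R|\le R$, where $R=C\sqrt n\ge1$.

## 3. Finite-Dimensional Models

We reduce the curvature equation in §3.1 and the Dirac equation in §3.2.

### 3.1 The Curvature Equation

Let $\Theta$ be the space of real 1-cochains that vanish on a fixed spanning tree. Then $\delta\Theta$ is the space of all coboundaries, and the integer cocycles in $\Theta$ form a copy of $H^1(X;\mathbb Z)$.

**Proposition 3.1 (Connection Space).** *For $\varepsilon>0$, one can compute in time polynomial in $n$ and $1/\varepsilon$ a frequency $\lambda$ and a rational subspace $\Xi$ of the domain of $J_\lambda$ such that the space*
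$$V=\{a=\mathrm{Wh}(\theta)+J_\lambda\xi\ :\ \theta\in\Theta,\ \xi\in\Xi\}$$
*has the following properties.*

*(a) $\|\delta\theta\|+\|\xi\|$ is at most a polynomial times $\|d^+a\|$.*

*(b) Every self-dual form $\omega\in L^2_1$ lies within $\varepsilon\|\omega\|_{L^2_1}$ of $W=d^+V\oplus\mathcal H^+$.*

*Proof.* Exact Gram–Schmidt, followed by rational rescaling, gives a nearly orthonormal rational basis of $\delta\Theta$. Its image under $\mathrm{Wh}$ has bounded condition number. Let $G\xi$ be the component of $dJ_\lambda\xi$ orthogonal to $\mathrm{Wh}(\delta\Theta)$. Then the matrix $G^*G$ is approximable.

Given $\eta>0$, diagonalize this matrix approximately. We obtain a rational subspace $\Xi$ such that
$$\|G\xi\|\ge\eta\|\xi\|\ \text{ on }\Xi,\qquad \|G\xi\|\le2\eta\|\xi\|\ \text{ on }\Xi^\perp .$$
By Stokes' theorem, $\|da\|=\sqrt2\,\|d^+a\|$. So $\|\xi\|\le\sqrt2\,\eta^{-1}\|d^+a\|$. The identity $\mathrm{Wh}(\delta\theta)=da-dJ_\lambda\xi$ then bounds $\|\delta\theta\|$. This proves (a), provided $\lambda$ and $1/\eta$ are polynomial.

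For (b), suppose $\|\omega\|_{L^2_1}=1$. Write $\omega=F^++h'$ with $F$ exact and $h'$ harmonic. We have $\|F\|=\sqrt2\,\|F^+\|$, $dF=0$ and $d{*F}=2\,dF^+$. The elliptic estimate therefore gives $\|F\|_{L^2_1}\le C$.

By Lemma 2.5, $F=\mathrm{Wh}(\delta\theta)+db$ with $\|b\|_{L^2_2}\le C$. Put $\xi=J_\lambda^*b$. By (2.2), $\|db-dJ_\lambda\xi\|\le C/\lambda$. The component of $\xi$ in $\Xi^\perp$ contributes a form within $C\eta$ of $\mathrm{Wh}(\delta\Theta)$. Thus $F$ lies within $C(\lambda^{-1}+\eta)$ of $dV$. Take $\lambda^{-1}$ and $\eta$ to be small constant multiples of $\varepsilon$. ∎

Part (a) bounds $\delta\theta$, but $\theta$ itself may be exponentially large. Property (c) of Definition 2.7 makes this harmless.

**Lemma 3.2 (Harmonic Forms).** *The spaces $d^+V$ and $\mathcal H^+$ have orthonormal bases that are approximable in $L^2$.*

*Proof.* By Proposition 3.1(a), $d^+V$ has an explicit basis with polynomial condition number. We orthonormalize it using the inverse square root of its Gram matrix.

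Let $\omega$ be an explicit self-dual form with polynomial $L^2_1$ norm. Apply Proposition 3.1 with a smaller tolerance $\varepsilon'$ to get a space $V'$. Subtracting from $\omega$ its projection to $d^+V'$ gives its harmonic part within $\varepsilon'\|\omega\|_{L^2_1}$. So the harmonic parts of the Fourier frame elements are approximable.

By (2.2), the map $J_\mu^*$ is nearly isometric on $\mathcal H^+$ when $\mu$ is a large constant. The Gram matrix of the corresponding harmonic parts therefore has $b^+$ eigenvalues near 1, and the rest are zero. Approximate diagonalization selects rational combinations that form a nearly orthonormal basis of $\mathcal H^+$. Orthonormalize as before. ∎

We take the form $h$ in (2.4) to be the first basis element of $\mathcal H^+$. Let $\Pi$ be the orthogonal projection onto $W$. The next estimate is the key step.

**Lemma 3.3 (A Priori Estimate).** *Take $\varepsilon$ to be a sufficiently small constant multiple of $n^{-3/2}$. Suppose that $0\le t\le1$, that $\|D_a\phi\|\le1$, and that*
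$$d^+a=(1-t)\,q(\phi)+t\,\Pi q(\phi)+h+e,\qquad e\in W,\quad\|e\|\le\tfrac12 . \tag{3.1}$$
*Then $\|\phi\|\ge1/C$, and $\|\phi\|$ and $\|d^+a\|$ are bounded by a polynomial $R_1$ in $n$.*

*Proof.* Write $q=q(\phi)$ and $u=\|\phi\|^2$. Pairing (3.1) with $h$ gives $|\langle q,h\rangle|\ge\frac12$. Since $|h|\le C$, this yields $u\ge1/C$.

Both $h$ and $e$ lie in $W$, so $\langle d^+a,q\rangle\ge\|\Pi q\|^2-\frac32\|\Pi q\|$. By (2.3),
$$\|\nabla_a\phi\|^2+\|\Pi q\|^2\le C(Ru+1).$$
Kato's inequality, the embedding $L^2_1\subset L^4$, and the bound $|\nabla q|\le C|\phi||\nabla_a\phi|$ now give
$$\|q\|+\|q\|_{W^{1,1}}\le C(Ru+1). \tag{3.2}$$
By duality, Proposition 3.1(b) gives
$$\|q\|_{L^2_{-1}}\le\|\Pi q\|+\varepsilon\|q\| .$$

Let $q_r$ be the chartwise mollification of $q$ at a small scale $r$. Then $\|q-q_r\|_{L^1}\le Cr\|q\|_{W^{1,1}}$ and $\|q_r\|\le Cr^{-1}\|q\|_{L^2_{-1}}$. The volume is at most $Cn$, so
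$$u\le C\|q\|_{L^1}\le C\Big(r+\frac{\varepsilon\sqrt n}{r}\Big)(Ru+1)+\frac{C\sqrt n}{r}\,(Ru+1)^{1/2}.$$
Choose $r$ to be a small constant multiple of $1/R$, and take $\varepsilon\le r^2/\sqrt n$. The first term on the right is then at most $u/2+1$. It follows that $u\le CnR^3$. Finally, (3.1) and (3.2) bound $\|d^+a\|$. ∎

Fix this $\varepsilon$. By Proposition 3.1(a), the closed forms in $V$ are exactly the Whitney forms of cocycles in $\Theta$. Put
$$B=V/H^1(X;\mathbb Z)\cong(\mathbb R/\mathbb Z)^{b_1}\times\mathbb R^M .$$
For coordinates, use an integer basis of cocycles, together with rational elements $a_1,\dots,a_M\in V$ whose forms $d^+a_j$ are nearly orthonormal. Both can be found in polynomial time.

**Proposition 3.4 (Reduction).** *The equations*
$$a\in B,\qquad D_a\phi=0,\qquad d^+a-\Pi q(\phi)-h=0\ \text{ in }W, \tag{3.3}$$
*taken modulo constant gauge transformations, compute $\pm SW(X,\mathfrak s)$.*

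*Proof.* Consider the homotopy given by $D_a\phi=0$ and (3.1) with $e=0$. It has no reducible solutions.

By Lemma 3.3 and (3.2), the form $\Pi q(\phi)$ ranges over a bounded subset of a finite-dimensional space of regular forms. In the pointwise Weitzenböck formula, the term $(1-t)|q|^2$ has the favorable sign. Hence $d^*d|\phi|^2\le C'|\phi|^2$, where $C'$ depends on $X$ but not on $t$. Together with the $L^2$ bound, this bounds $\phi$ uniformly, and so bounds $d^+a$ uniformly. The usual gauge fixing and elliptic bootstrapping show that the total solution set is compact. We may therefore compute at $t=1$.

At $t=1$, the component of the curvature equation orthogonal to $W$ is $(1-\Pi)d^+a=0$. This linear map surjects onto $W^\perp$, because $\mathcal H^+\subset W$. Its kernel is $V$ plus the closed forms. So it cuts out $B$ transversely in the space of connections modulo based gauge transformations. The remaining equations are (3.3). ∎

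### 3.2 The Dirac Equation

Let $B_0\subset B$ be the product of the torus with a coordinate box of polynomial size, whose interior contains every $a$ with $\|d^+a\|\le R_1$.

For $a=\mathrm{Wh}(\theta)+J_\lambda\xi$ in $B_0$, we use the spinor bundles of Definition 2.7 for the cochain $\theta_0+\theta$, and subtract $2\pi i\,J_\lambda\xi$ from the connection. By properties (a) and (b) of that definition, this represents $\nabla_a$ and is periodic in the torus directions. By property (c) and Proposition 3.1(a), the connection forms and transition functions have polynomial $C^3$ norms. The elliptic estimates for $D_a$ and $D_a^*$ therefore hold with polynomial constants, uniformly on $B_0$.

Let $J_\mu:\mathbb C^N\to L^2(S^-)$ be a Fourier frame, and define
$$L_a(\phi,y)=D_a\phi-J_\mu y,\qquad K_a=\ker L_a .$$
We regard $L_a$ as a closed operator on $L^2(S^+)\oplus\mathbb C^N$. Let $\pi_a$ be the orthogonal projection onto $K_a$.

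**Lemma 3.5 (Kernel Bundle).** *For a suitable polynomial $\mu$, the following hold on $B_0$.*

*(a) $L_a$ is surjective, and $\|L_ax\|^2\ge\frac12\|x-\pi_ax\|^2$. In particular, the spaces $K_a$ form a complex vector bundle.*

*(b) Unit vectors of $K_a$ have polynomial $L^2_2$ norm.*

*(c) Let $g$ be a Fourier frame element of $S^+$ of polynomial frequency, or a basis vector of $\mathbb C^N$. Then $\pi_ag$ is approximable in $L^2_1$ at rational points $a$.*

*Proof.* By (2.2) and the elliptic estimate for $D_a^*$, a polynomial $\mu$ ensures that
$$\|\psi\|^2-\|J_\mu^*\psi\|^2\le\tfrac12\big(\|D_a^*\psi\|^2+\|\psi\|^2\big).$$
Hence $\|L_a^*\psi\|^2\ge\frac12\|\psi\|^2$, which gives (a). Part (b) is the elliptic estimate applied to $D_a\phi=J_\mu y$.

For (c), note that $\|g\|\le1$. Given $p\ge1$, put
$$E(x)=\|x-g\|^2+p^2\|L_ax\|^2 .$$
Among vectors $x=(J_{\mu'}\xi,y)$, minimize $E(x)+p^{-1}\|(\xi,y)\|^2$. This is a linear system with approximable entries and polynomial condition number.

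By (b) and (2.2), for a large polynomial $\mu'$ the Fourier truncation of $\pi_ag$ has $E\le\|g-\pi_ag\|^2+1/p$. Its coefficient vector has norm at most 1. So the minimizer $x$ satisfies
$$E(x)\le\|g-\pi_ag\|^2+2/p\le 3 .$$
Therefore $\|L_ax\|\le2/p$, and $\|x-\pi_ax\|\le3/p$ by (a). Splitting $x-g$ along $K_a$ and $K_a^\perp$ gives
$$\|\pi_a(x-g)\|^2\le2/p+2\|x-\pi_ax\|\le8/p .$$
Thus $x$ is within $O(p^{-1/2})$ of $\pi_ag$ in the graph norm of $L_a$. That norm controls the $L^2_1$ norm up to a polynomial factor. ∎

We now place this bundle in a fixed coordinate space. By (b) and (2.2), there is a polynomial $\mu''$ for which the map
$$j_a(\phi,y)=(J_{\mu''}^*\phi,\;y)\in\mathbb C^{N'}$$
satisfies $\|j_ax\|^2\ge\frac34\|x\|^2$ on $K_a$. The matrix $j_a\pi_aj_a^*$ then has spectrum in $\{0\}\cup[\frac34,1]$. Let $P_a$ be the orthogonal projection onto its image.

**Definition 3.6 (Model Section).** For $a\in B_0$ and $z\in\mathbb C^{N'}$, write $(\phi,y)=\pi_aj_a^*z$ and define
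$$s(a,z)=\big((1-P_a)z,\ \ y,\ \ 0,\ \ d^+a-\Pi q(\phi)-h\big).$$
This is a section of
$$\mathcal E=\ker P_a\oplus\mathbb C^N\oplus\mathbb C^k\oplus W .$$
It is equivariant for the circle, which acts by scalars on $z$ and on the first three summands.

In the basis of Lemma 3.2, the section is specified by polynomially many *model matrices*: the projection $P_a$, the linear map $z\mapsto y$, the Hermitian forms giving the coordinates of $\Pi q(\phi)$, and the constant matrix of $d^+$.

**Proposition 3.7 (Properties of the Model).** *There is a region $\Omega=B_0\times\{r_0\le\|z\|\le r_1\}$, with $1/r_0$ and $r_1$ polynomial, such that the following hold.*

*(a) (Margin) $\|s\|\ge\frac12$ on $\partial\Omega$.*

*(b) (Euler Number) The Euler number of $\mathcal E/S^1$ over $\Omega/S^1$, relative to $s$ on the boundary, is $\pm SW(X,\mathfrak s)$.*

*(c) (Computability) The model matrices are approximable at rational points of $B_0$. They vary by at most $1/p$ over distances $2^{-\ell}$, for some $\ell$ polynomial in $p$ and the input length.*

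*Proof.* (a) Suppose $\|s(a,z)\|\le\frac12$. Then $\|D_a\phi\|=\|J_\mu y\|\le\frac12$, and Lemma 3.3 applies with $t=1$. So $a$ is interior to $B_0$, and $\|z\|\ge\|\phi\|\ge1/C$. Also
$$\|z\|\le\|P_az\|+\tfrac12\le2\|(\phi,y)\|+\tfrac12\le2R_1+2 .$$
Choose $r_0$ and $r_1$ outside this range.

(b) The first component of $s$ cuts out $\operatorname{im}P_a$ transversely, and $\pi_aj_a^*$ maps this space isomorphically onto $K_a$. By Lemma 3.5(a), $K_a$ is in turn cut out transversely by $L_a(\phi,y)=0$.

The pair of equations $L_a(\phi,y)=0$, $y=0$ is an invertible linear transform of the pair $D_a\phi=0$, $y=0$. All these changes are complex linear, so they preserve orientations. Hence the first, second and fourth components of $s$ define the same Euler class as (3.3). The third summand contributes $c_1(\mathcal L)^k$, up to sign. Now apply Proposition 3.4.

(c) Lemma 3.5(c) approximates the columns of $\pi_aj_a^*$ in $L^2_1$, and hence in $L^4$. This approximates $z\mapsto y$ and $j_a\pi_aj_a^*$. The spectral gap then gives $P_a$, and Lemma 3.2 gives the remaining matrices.

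The entries of the linear system in Lemma 3.5 are Lipschitz in the coordinates of $a$. Their Lipschitz constants are at most exponential in a polynomial, because our basis of $V$ has polynomial bit length. The system has polynomial condition number, so the resulting approximations to the model matrices obey bounds of the same kind. These approximations are uniformly accurate on $B_0$, which gives the last assertion. ∎

## 4. The Tensor Diagram

It remains to evaluate one Euler number. We integrate the Thom form of Mathai and Quillen [MQ]. This is a rigorous finite-dimensional instance of the Atiyah–Jeffrey description of topological path integrals [AJ].

*Proof of Theorem 1.1.* In this proof, *exponential* means at most $2^\ell$, with $\ell$ polynomial in the input length.

*Step 1: Interpolation.* The model matrices are only known to inverse-polynomial accuracy, whereas integration in polynomial dimension needs more. So we replace them by an exactly specified nearby family.

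Divide $B_0$ into cubes of inverse-exponential size, and triangulate each cube by ordering its coordinates. The simplex containing a rational point has polynomially many vertices, and it can be found by sorting. At each vertex, run the deterministic approximation algorithm of Proposition 3.7(c), keeping the Hermitian matrices Hermitian. Interpolate linearly over the simplices.

Replace the interpolant of $P_a$ by its spectral projection $P'_a$ onto the eigenvalues greater than $\frac12$. Because of the spectral gap, $P'_a$ is given by a geometrically convergent matrix power series.

This defines an equivariant bundle $\mathcal E'$ with a continuous, piecewise smooth section $s'$. For a suitable inverse-polynomial tolerance, the straight-line homotopy of matrices, followed by spectral projection, keeps the norm of the section above $\frac13$ on $\partial\Omega$. So the relative Euler number is still $\pm SW(X,\mathfrak s)$.

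On each simplex, the new data and their first two derivatives are exponentially bounded. They can be evaluated to any polynomial number of bits in polynomial time.

*Step 2: An integral.* Give $\mathcal E'/S^1$ the connection induced by orthogonal projection and by the circle connection $\operatorname{Im}(z^*dz)/\|z\|^2$. Let $\mathcal F$ be its curvature and $r$ its real rank. By the index formula, $r=\dim\Omega/S^1$.

Put $\zeta(t)=\max(0,\frac1{32}-t)^{r+2}$. In the conventions of [BGV, §1.6], the Berezin integral of
$$\zeta\big(\tfrac12\|s'\|^2+i\nabla s'+\mathcal F\big) \tag{4.1}$$
is a closed $r$-form, where (4.1) is defined by its finite Taylor expansion about $\frac12\|s'\|^2$. After division by
$$\pm\, i^r\int_{\mathbb R^r}\zeta^{(r)}\big(\tfrac12\|v\|^2\big)\,dv ,$$
it is the pullback of a Thom form. This constant is explicit and nonzero, and both it and its reciprocal are exponentially bounded.

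The form is supported where $\|s'\|\le\frac14$, so its integral is the relative Euler number. Piecewise smoothness causes no difficulty, since the form is pulled back from a universal form by a continuous, piecewise smooth map.

*Step 3: A finite sum.* The slice where $z_1$ is real and positive parametrizes $\Omega/S^1$ up to measure zero. Extending the integrand by zero gives an integral over a box of dimension $r$ and polynomial side length.

At a given point, choose a unitary frame of $\ker P'_a$ by a fixed numerical procedure. Expanding (4.1) writes the integrand as a sum indexed by an integer at most $r$ and two permutations of $r$ letters. Each term is an explicit coefficient times a derivative of $\zeta$ and at most $r$ entries of $\nabla s'$ and $\mathcal F$. So each term can be computed to any polynomial number of bits in polynomial time.

The integrand is independent of the frame and is exponentially bounded. Over each simplex of $B_0$ it has an exponential Lipschitz constant, and the walls between simplices lie in exponentially many hyperplanes. A Riemann sum on a sufficiently fine inverse-exponential grid therefore has error at most $\frac18$.

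The combined sum over grid points and terms is indexed by strings $x$ of polynomial length. Round each weighted term to $2^{1-m}G(x)$, with $G(x)\in\mathbb Z$ and $m$ a sufficiently large polynomial. This adds an error of at most $\frac18$, so
$$\Big|\,2^{1-m}\sum_xG(x)\mp SW(X,\mathfrak s)\Big|\le\tfrac14 .$$
The function $G$ is computable in polynomial time, so we can construct a circuit for it in polynomial time. Lemma 2.1 produces $\mathcal N$ and the #P query. ∎

## 5. Examples and Calculations

We now prove Theorem 1.2, using the following theorem of Fintushel and Stern.

**Theorem 5.1** ([FS]). *Let $X_K$ be obtained from an elliptic K3 surface by knot surgery on a regular fiber, using a knot $K\subset S^3$. Then $X_K$ is homeomorphic to K3, and its Seiberg–Witten polynomial is, up to sign, the symmetrized Alexander polynomial $\Delta_K$. In particular, for the spin structure $\mathfrak s_0$, the number $|SW(X_K,\mathfrak s_0)|$ is the absolute value of the constant term of $\Delta_K$.*

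Write $A(t)=3-t-t^{-1}$ for the Alexander polynomial of the figure-eight knot.

**Example 5.2 (Exotic K3 Surfaces).** The constant terms of $A(t)^j$ are $1,3,11,45,\dots$. So the diagrams of Theorem 1.1 distinguish infinitely many smooth structures on K3.

Large exponents can be encoded in small triangulations.

**Lemma 5.3.** *There is a constant $\nu_0$ with the following property. Given positive integers $w_1,\dots,w_l$ in binary, one can construct in polynomial time a triangulation of valence at most $\nu_0$ of a manifold $X_K$ with $\Delta_K=\prod_iA(t^{w_i})$.*

*Proof.* Let $S^3=H\cup H'$ be the standard genus 3 Heegaard splitting. Handle slides of $H$ can be realized by ambient isotopies that return $H$ to itself. So every matrix in $SL_3(\mathbb Z)$ is induced on $H_1(H)$ by an orientation-preserving diffeomorphism of $(S^3,H)$. Fix such diffeomorphisms for the three block matrices
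$$\begin{pmatrix}1&0\\ e_1&I\end{pmatrix},\qquad \begin{pmatrix}1&0\\ e_2&I\end{pmatrix},\qquad \begin{pmatrix}1&0\\0&\Phi\end{pmatrix},\qquad\text{where }\Phi=\begin{pmatrix}2&1\\1&1\end{pmatrix}$$
and $e_1,e_2$ are the standard basis of $\mathbb Z^2$.

Conjugating the first two by powers of the third replaces $e_i$ by $\Phi^je_i$. The first coordinates of these vectors run through all the Fibonacci numbers. The greedy algorithm writes $w$ as a sum of $O(\log w)$ Fibonacci numbers. So we can find a word $g$ of length $O(1+\log^2w)$ in our diffeomorphisms whose matrix has $(2,1)$ entry $w$. This use of Fibonacci numbers comes from [Ri].

Let $\alpha\subset H$ be the core of the first handle, and let $\beta\subset H'$ be the standard core dual to the second handle. Then $g(\alpha)$ and $\beta$ are unknots with linking number $\pm w$. Replace a neighborhood of $\beta$ by the figure-eight exterior, exchanging meridian and longitude. This turns $g(\alpha)$ into a satellite knot $K_w\subset S^3$ with winding number $w$ and unknotted pattern. Hence $\Delta_{K_w}=A(t^w)$.

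The exterior of $K_w$ consists of two fixed end blocks and one mapping cylinder for each letter of $g$. Since $g$ is a diffeomorphism of $S^3$, the meridian and longitude are fixed curves on an end block. The exterior of $K=K_{w_1}\#\cdots\#K_{w_l}$ is obtained by adding copies of the product of a circle with a pair of pants.

Thus $X_K$ is assembled from polynomially many copies of finitely many blocks: the products of the blocks above with $S^1$, and the complement of a fiber in K3. Triangulate each block once, with collars and matching boundary triangulations. The valence of the result is bounded. ∎

*Proof of Theorem 1.2.* We reduce from counting subset sums, which is #P-complete. Given positive integers $u_1,\dots,u_l,U$ in binary, let $S$ be the number of subsets of the $u_i$ with sum $U$. We may assume $l$ is odd, by appending $U+1$ if necessary.

Choose an even integer $b>4(l+U+\sum u_i)$, and define the odd numbers
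$$w_i=1+u_ib+b^{i+1},\qquad w_i'=1+b^{i+1},\qquad w_0=l+Ub+\sum_{i=1}^lb^{i+1}.$$
Put
$$P(t)=\prod_{i=1}^lA(t^{w_i})A(t^{w_i'}),\qquad P'(t)=P(t)A(t^{w_0}).$$

Suppose that $\sum(\epsilon_iw_i+\epsilon'_iw'_i)=w_0$ with $\epsilon_i,\epsilon_i'\in\{-1,0,1\}$. Comparing digits in base $b$, this holds exactly when $\epsilon_i+\epsilon_i'=1$ for all $i$ and $\sum\epsilon_iu_i=U$. Each pair $(\epsilon_i,\epsilon_i')$ is then $(1,0)$ or $(0,1)$, and contributes a factor $-3$. So the coefficient of $t^{\pm w_0}$ in $P$ is $(-3)^lS$.

Let $p_0$ and $p_0'$ be the constant terms of $P$ and $P'$. Then
$$p_0'=3p_0+2\cdot3^lS .$$
Both constant terms are positive: all the exponents $w_0,w_i,w_i'$ are odd, so substituting $-t$ for $t$ makes every coefficient nonnegative.

By Theorem 5.1 and Lemma 5.3, $p_0$ and $p_0'$ are the values of $|SW(\,\cdot\,,\mathfrak s_0)|$ on two homotopy K3 surfaces that we can triangulate in polynomial time. To encode $\mathfrak s_0$, solve $\delta x=w_2$ mod 2 for the cocycle $w_2$ of §2.3, and let $c$ be the coboundary of an integer lift of $x$. Two evaluations of the invariant therefore determine $S$. ∎

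## 6. Relation to the Trisection Invariant

Let $\mathcal H$ be the Hopf triplet of $\mathbb C[A_5]$ with its trivial $R$-matrix. By [CCC1, §5], the invariant $\tau_{\mathcal H}$ is the dichromatic invariant of $\mathrm{Rep}(A_5)$. By [BB], this gives
$$\tau_{\mathcal H}(X)=|\mathrm{Hom}(\pi_1X,A_5)| .$$

*Proof of Corollary 1.3.* The formula shows that $\tau_{\mathcal H}$ lies in #P on triangulated 4-manifolds. By Theorem 1.2, it reduces to the Seiberg–Witten invariant.

Conversely, Kuperberg and Samperton [KS] proved that counting homomorphisms $\pi_1Y\to A_5$ is #P-hard for triangulated homology 3-spheres $Y$. Let $Y^\circ$ be $Y$ minus an open ball. The closed 4-manifold $\partial(Y^\circ\times D^2)$ has the same fundamental group as $Y$, and it can be triangulated in polynomial time. So $\tau_{\mathcal H}$ is #P-hard. By Theorem 1.1, the Seiberg–Witten invariant reduces to it. ∎

Thus $\tau_{\mathcal H}(X)$ sees only the fundamental group of $X$, but the values of $\tau_{\mathcal H}$ on auxiliary manifolds of polynomial size determine $|SW(X,\mathfrak s)|$.
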